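# The Yang–Lee edge singularity in six dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Above the critical temperature, the limiting distribution of the Lee–Yang zeros of a ferromagnet has a gap, and it is singular at the edge of that gap. Physicists describe this singularity by a field theory with an imaginary cubic interaction. They predict that six is its upper critical dimension, and that in this dimension the mean-field law acquires a logarithm to the power $1/3$. This paper proves the prediction for finite-range, sufficiently spread-out Ising models on $\mathbb Z^6$: the fraction of zeros within distance $x$ of the edge is asymptotic to a constant times $x^{3/2}(\log\frac1x)^{1/3}$. The same correction is obtained for a weakly repulsive gas in $\mathbb R^6$ and for continuum branched polymers in $\mathbb R^8$. The proof uses a renormalization group in which large fields are controlled by a field-dependent shift of the integration contour.

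*Key words and phrases.* Lee–Yang zeros, Ising model, Mayer series, branched polymers, renormalization group.

*2020 Mathematics Subject Classification.* 82B27, 82B28, 82B20.

## 1. Introduction

Lee and Yang [24] proved in 1952 that the partition function of an Ising ferromagnet can vanish only at imaginary values of the magnetic field. At high temperature the zeros avoid an interval around the origin, whose endpoint is called the Yang–Lee edge. Kortman and Griffiths [22] observed that the density of zeros should behave like a power $x^\sigma$ of the distance to the edge. Fisher [14] identified the edge as a critical point governed by an $i\phi^3$ field theory, and concluded that $\sigma$ takes its mean-field value $1/2$ above six dimensions. The same theory is expected to describe repulsive gases at negative activity [28], and branched polymers in two more dimensions [27]. See [10] for a survey.

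In dimension six, perturbative calculations predict that the singular part of the free energy is $x^{3/2}|\log x|^{1/3}$. This was derived by Ruiz-Lorenzo [31], and it matches an earlier prediction of Lubensky and Isaacson [25] for branched polymers in dimension eight.

The published rigorous results are of a different kind. The zeros are understood in one dimension, for the Curie–Weiss model [21], and on hierarchical lattices [6]. Brydges and Imbrie [7] proved an exact identity between repulsive gases and continuum branched polymers, and Hara and Slade [18] proved mean-field behavior for spread-out lattice trees above dimension eight. Logarithmic corrections at an upper critical dimension are known for the $\phi^4$ model [15, 19], for weakly self-avoiding walk [4], and for long-range percolation [20]. We know of no earlier proof of the edge exponent in six dimensions for a finite-range model, even without the logarithm.

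The main obstacle to a rigorous renormalization group is that $|e^{-ig\phi^3}|=1$ for real $\phi$. Large fields are suppressed only by oscillation, which is lost on taking absolute values. Gawędzki and Kupiainen [16] overcame a related difficulty by contour deformation, for a hierarchical $\phi^4$ model with negative coupling. Here we translate each fluctuation field by an imaginary function of the background field. The translation is quadratic in the background for moderate fields and saturates for large ones. It converts oscillation into decay while staying in a strip of analyticity, and rescaling then restores the width of the strip.

### 1.1. The models

Fix a smooth, radial, compactly supported function $v\ge0$ on $\mathbb R^6$ with $\hat v\ge0$ and $\int v=1$.

For a positive integer $\ell$, the Ising model with range parameter $\ell$ and magnetic field $i\tau$ has partition function
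$$\mathcal Z(\tau)=\sum_{\sigma}\exp\Big(\frac\beta2\sum_{x,y}\ell^{-6}v\Big(\frac{x-y}{\ell}\Big)\sigma_x\sigma_y+i\tau\sum_x\sigma_x\Big),$$
where the spins $\sigma_x=\pm1$ live on a six-dimensional discrete torus. In this normalization the mean-field critical point is $\beta=1$. The zeros of $\mathcal Z$ are real and $\pi$-periodic. Since the free energy has a thermodynamic limit, the empirical distribution of the zeros in $[0,\pi]$ converges to a probability measure $\mathcal N$, symmetric about $\pi/2$. The edge is $\tau_c=\min\operatorname{supp}\mathcal N$. For $0\le\tau<\tau_c$, the susceptibility is the limit of $-(\log\mathcal Z)''$ per site:
$$\chi(\tau)=\int\frac{d\mathcal N(t)}{\sin^2(t-\tau)}.$$

The second model is the gas in $\mathbb R^6$ with pair potential $\varepsilon^2v$ and activity $z$. Its pressure is the Mayer series $\sum_n\mathsf b_nz^n$, whose radius of convergence we call $z_c$. By Groeneveld's theorems [17], [30, Section 4.5], we have $(-1)^{n-1}\mathsf b_n\ge0$, and the finite-volume pressures are analytic and converge to this series for $|z|<1/(e\varepsilon^2)$.

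### 1.2. Main results

Our main result is the predicted law for the Ising model.

**Theorem 1.1 (Yang–Lee edge in six dimensions).** *Let $0<\beta<1$. For every sufficiently large $\ell$ there is a constant $\mathcal A>0$ such that, as $x\downarrow0$,*
$$\chi(\tau_c-x)\sim\mathcal A\,x^{-1/2}\Big(\log\frac1x\Big)^{1/3},\qquad \mathcal N([\tau_c,\tau_c+x])\sim\frac{4\mathcal A}{3\pi}\,x^{3/2}\Big(\log\frac1x\Big)^{1/3}.$$

The range $\ell$ stays fixed as $x\to0$. It is taken large only to make the initial coupling small, and for that reason the nearest-neighbor model is not covered. The next theorem shows that the gas has the same singularity.

**Theorem 1.2 (Repulsive-core singularity).** *For every sufficiently small $\varepsilon>0$ there is a constant $\mathcal A>0$ such that, as $z\uparrow z_c$ and $N\to\infty$,*
$$\sum_nn^2|\mathsf b_n|z^n\sim\mathcal A\,\frac{|\log(1-z/z_c)|^{1/3}}{(1-z/z_c)^{1/2}},\qquad \sum_{n\le N}n^2|\mathsf b_n|z_c^n\sim\frac{2\mathcal A}{\sqrt\pi}\,N^{1/2}(\log N)^{1/3}.$$

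Suppose also that $v$ is radially nonincreasing, and write $e^{-\varepsilon^2v(x)}=W(|x|^2)$. The weight of branched polymers in $\mathbb R^8$ with $n$ monomers is
$$\mathsf c_n=\frac1{n!}\sum_T\int\prod_{ij\in T}2W'(|y_i-y_j|^2)\prod_{ij\notin T}W(|y_i-y_j|^2)\,dy_2\cdots dy_n,$$
where $y_1=0$ and $T$ ranges over trees on $\{1,\dots,n\}$. The theorem of Brydges and Imbrie [7] says that $\mathsf c_n=(2\pi)^{n-1}|\mathsf b_n|$. Theorem 1.2 therefore gives the predicted law $n^{-5/2}(\log n)^{1/3}$ in summed form. We do not prove it for individual $n$.

**Corollary 1.3 (Branched polymers in eight dimensions).** *For small $\varepsilon$, the sum $\sum_{n\le N}n^2\mathsf c_n(z_c/2\pi)^n$ is asymptotic to a positive constant times $N^{1/2}(\log N)^{1/3}$.*

Several parts of the method are standard. We use the polymer formalism of Brydges and Yau [9], a finite-range decomposition of the kind in [3], the reblocking of small polymers to single blocks from [2], and the absorption of quadratic terms into the covariance as in [13]. The treatment of large fields is in Section 3, and the logarithm is computed in Section 4.

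### 1.3. Partition functions as Gaussian integrals

After a change of length unit, we may assume that $v$ is supported in $|x|\le1/10$. Let $\Lambda$ be a continuum torus of integer side. Write $\mathbb E_\Sigma$ for expectation over the centered real Gaussian field whose covariance is the Fourier multiplier $\Sigma$. For both models, evaluating the Gaussian moments gives
$$\mathcal Z(\tau)=\text{const}\cdot\mathbb E_{\hat v}\exp\Big(-\varepsilon^{-2}\int_\Lambda P(\tau-i\varepsilon\phi)\,d\nu\Big).\tag{1.1}$$

* For the Ising model, $P=-\beta\log\cos$ and $\varepsilon^2=\beta\ell^{-6}$. The measure $\nu$ has mass $\ell^{-6}$ at each point of $\ell^{-1}(\mathbb Z+\frac12)^6$, so the integrand is a product of cosines.
* For the gas, $P=\exp$ and $\nu$ is Lebesgue measure. Here $\mathcal Z(\tau)$ is the partition function at activity $-\varepsilon^{-2}e^{\tau-\varepsilon^2v(0)/2}$.

Thus $\mathcal Z$ is the expectation of a real functional of a Gaussian field of negative variance, in the sense of Chatterjee [12, Section 2.4]. The zero-dimensional gas integral is evaluated by a constant contour shift in [12, Section 2.8], and such a shift is also our first step.

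Let $\vartheta\ge0$ be the smallest solution of $P''(\vartheta)=1$. Then $P'''(\vartheta)$ and $P''''(\vartheta)$ are positive, and $\tau_*=\vartheta-P'(\vartheta)$ is the mean-field edge. For real $x$ near $\vartheta$ and all real $t$,
$$\operatorname{Re}P(x-it)\ge P(x)-\tfrac12P''(x)t^2+c\min(t^2,t^4).\tag{1.2}$$
For the gas this is a bound on $\cos t$. For the Ising model it follows from $|\cos(x-it)|^2=\cos^2x+\sinh^2t$ and the inequality $\log(1+ay)\le a\log(1+y)$ for $a\ge1$, $y\geq 0$.

**Conventions.** We choose, in this order, large constants $s$ and $M$, a small $\delta$, a large integer $L$, and a large $A$. The coupling $g$ is then taken small. The positive constants $C,c$ do not depend on $\delta,L,A$, whereas the constants in $\lesssim$ and $O(\cdot)$ may. No constant depends on $g$ or on the torus, whose side is always a large power of $L$. The pairing $\langle\cdot,\cdot\rangle$ is bilinear.

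## 2. A class of effective models

This section defines the class of integrals on which the renormalization group acts, and shows that (1.1) belongs to it.

### 2.1. Covariances

A multiplier has *range* $R$ if its kernel is supported in $|x|\le R$. Ranges add under multiplication. We use two standard facts. By the Paley–Wiener theorem, a radial multiplier that vanishes at $0$ can be divided by $p^2$ without increasing its range. By Bernstein's inequality, a bound of order $(1+|p|)^{-k}$ on a multiplier of bounded range holds also for its derivatives.

Let $a,y\ge0$ be radial multipliers of range $1/10$, and put $\omega=(y-y(0))(1+p^{-2})$. We call the covariance $\Sigma=a/y$ *regular* if
$$a\le M(1+|p|)^{-s},\qquad M^{-1}\le\omega\le M,\qquad a(0)=\omega(0).$$
Its mass is given by $m^2=1/\Sigma(0)$. If $m=0$, then $1/\Sigma=p^2+O(p^4)$ near $0$. Let $\mathbb P_\Sigma$ be the associated Gaussian measure. When $m=0$, the spatial average of the field is integrated against Lebesgue measure.

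Fix a smooth radial probability density supported in $|x|\le1/200$ whose Fourier transform $\Pi$ is nonnegative. Set $D_*=(1-\Pi^2)/p^2$. By Newton's theorem, the kernel of $D_*$ is nonnegative and is supported in $|x|\le1/100$.

**Lemma 2.1.** *Let $\Sigma$ be regular, with $m$ sufficiently small depending on $L$. Then $\Sigma=\Gamma+\Sigma'$, where $\Gamma,\Sigma'\ge0$, the range of $\Gamma$ is $L/20$, and*
$$\Gamma\lesssim(1+|p|)^{-s},\qquad|L^{-2}\Gamma(p/L)-D_*(p)|\le\delta/2.$$
*Put $\mu_0=1/\Sigma'(0)$. If $\mu,z$ are sufficiently small real numbers with $\mu_0+\mu\ge0$, then there is $\theta=1+O(m^2+|\mu|+|z|)$ such that*
$$\Sigma_+(p)=\theta^{-2}L^{-2}\big(1/\Sigma'+\mu+zp^2\big)^{-1}(p/L)$$
*is regular. If $m=\mu=0$, then $\theta^{-2}=1+z$.*

*Proof.* Let $n=\lfloor\sqrt L\rfloor$ and
$$\gamma=(1-\Pi(Lp))(1+p^{-2})M^{-1}\sum_{j<n}(1-\omega/M)^j.$$
This multiplier has range $L/150$, and
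$$y\gamma=(1-\Pi(Lp))\big(1-(1-\omega/M)^n\big)+y(0)\gamma.$$
Hence $0\le y\gamma\le2$ and $|1-y\gamma-\Pi(Lp)|\le L^{-s}$. Define
$$y'=1-(1-y\gamma)^2,\qquad\Gamma=a\gamma(2-y\gamma)=\Sigma y',\qquad a'=\Gamma(1-y').$$
Then $\Sigma'=\Sigma(1-y')=a'/y'$ is nonnegative, and $a',y'$ have range $L/10$.

Put $k=(1+p^2)a/\omega$, a Lipschitz function with $k(0)=1$. Up to a relative error $3L^{-s}$, we have $L^{-2}\Gamma(p/L)=k(p/L)D_*(p)$. Since $D_*$ tends to zero at infinity, the claims about $\Gamma$ follow.

Now $\Sigma_+=a_+/y_+$, where
$$a_+(p)=\theta^{-2}L^{-2}a'(p/L),\qquad y_+(p)=\big(y'+(\mu+zp^2)a'\big)(p/L).$$
We have $\theta^2a_+\le3k(p/L)D_*(\Pi^2+L^{-2s})$. Use $k(p/L)\le2$ for $|p|\le\sqrt L$, and $k(q)\le M^2(1+|q|)^{2-s}$ otherwise. This bounds $\theta^2a_+$ by a multiple of $(1+|p|)^{-s}$, with a constant independent of $M$ once $L$ is large.

The difference $y_+-(1-\Pi^2)$ is radial, uniformly small, and of range $1/10$. By Bernstein's inequality, $\omega_+$ is therefore uniformly close to $(1+p^2)D_*$, which is bounded above and below. So the required inequalities hold if $M$ is large.

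Finally, choose $\theta$ so that $a_+(0)=\omega_+(0)$. For fixed $a$ and $\omega$, this makes $\theta$ a smooth function of $y(0),\mu,z$, with derivatives $O(1)$. If $y(0)=\mu=0$, then $1/\Sigma'=p^2+O(p^4)$ because $\Gamma$ is bounded, and so $\theta^{-2}=1+z$. ∎

### 2.2. Polymer activities

A *block* is a closed unit cube with integer vertices. A *polymer* $X$ is a connected union of blocks, $|X|$ is their number, and $X^+$ is the $1/4$-neighborhood of $X$ in the maximum norm. Let $\|\phi\|_X$ be the $C^6$ norm on $X^+$, and let
$$|\phi|_b^2=\sum_{2\le|\alpha|\le10}\int_{b^+}|\partial^\alpha\phi|^2.$$
For a coupling $g>0$, put
$$\rho=g^{-0.51},\qquad r=g^{-2/3},\qquad w(t)=\rho^{-4}t^2\min(t,r)^2,$$
$$\Omega(X,\psi)=\exp\sum_{b\subset X}\big(w(\|\psi\|_b)+g^{1/10}|\psi|_b^2\big).$$

An *activity* $K$ assigns to each polymer an analytic function $K(X,\cdot)$ on $\{\phi\in C^6(X^+):\|\operatorname{Im}\phi\|_X<\rho\}$. We require covariance under the isometries of the block tiling, and the reality condition $K(X,-\bar\phi)=\overline{K(X,\phi)}$. Define
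$$\|K(X)\|=\sup_{\psi,\eta}\frac{|K(X,\psi+\eta)|}{\Omega(X,\psi)},\qquad\|K\|=\sum_{X\supset b}A^{|X|-1}\|K(X)\|.$$
The supremum is over real $\psi\in H^{10}$ and complex $\eta$ with $\|\eta\|_X<\rho$. Let $\Xi_K(\phi)$ be the sum of $\prod_iK(X_i,\phi)$ over all families of disjoint polymers, including the empty family.

For $0<R\le\infty$, write
$$f_R(x)=\frac{gx^2/2}{1+x^2/R^2}.$$
An *effective model* consists of a coupling $g$ and the following data:

* a real number $h$ with $|h|\le g^{2/3}$;
* a regular covariance $\Sigma$;
* a radial multiplier $D\ge0$ of range $1/10$, which either equals the constant $d$ of Lemma 2.2 or satisfies $|D-D_*|\le\delta$;
* an activity with $\|K\|\le g^{1/4}$.

Its Boltzmann factor is
$$Z=e^{-V}\Xi_K,\qquad V(\phi)=\int\Big(\frac{ig}6\phi^3+ih\phi+\frac12f_r(\phi)\,Df_r(\phi)\Big).$$

### 2.3. The initial model

Define $\varsigma>0$ by $1-\hat v=\varsigma^2p^2+O(p^4)$.

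**Lemma 2.2.** *Put $\alpha_0=1/(\varepsilon\varsigma)$ and*
$$g_0=\frac{\varepsilon P'''(\vartheta)}{\varsigma^3},\qquad h_0=\alpha_0(\tau_*-\tau),\qquad\Sigma_0=\frac{\varsigma^2\hat v}{1-\hat v},\qquad D_0=d=\frac{\varsigma^2P''''(\vartheta)}{3P'''(\vartheta)^2}.$$
*If $\varepsilon$ is small and $|h_0|\le g_0^{2/3}$, these data and an activity $K_0$ independent of $\tau$ form an effective model. For real $x$,*
$$\mathcal Z(\tau+x)=\text{const}\cdot e^{|\Lambda|(\vartheta-\tau-x)^2/2\varepsilon^2}\int Z_0(\phi)\,e^{i\alpha_0x\int\phi}\,d\mathbb P_{\Sigma_0}.$$

*Proof.* The covariance is regular if $M$ is large. Let $Q(u)=\varepsilon^{-2}P(\vartheta-i\varepsilon u/\varsigma)$, and let $Q_k$ be its Taylor polynomial of degree $k$. In (1.1), shift $\phi$ by $i(\vartheta-\tau-x)/\varepsilon$, replace $\phi$ by $\phi/\varsigma$, and move the quadratic term of $Q$ into the Gaussian measure. This gives the stated identity, with
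$$Z_0(\phi)=\exp\Big(-\int Q(\phi)\,d\nu+\int Q_2(\phi)\,dx-ih_0\int\phi\Big).$$

Write $g=g_0$. For $|u|\le c/g$,
$$Q-Q_2=\tfrac{ig}6u^3+\tfrac d2f_\infty(u)^2+O(g^3|u|^5).$$
Put $\mathcal R=Q-Q_3-\frac d2f_r^2$. Then $|\mathcal R(u)|\le Cg^{0.27}(1+|u|/\rho)^6$ in this range.

We claim that $\operatorname{Re}\mathcal R(u)\ge0$ when $|\operatorname{Im}u|\le\rho$ and $|u|\ge C\rho$. If $|u|\le c/g$, then
$$\operatorname{Re}(f_\infty^2-f_r^2)\ge cg^2|u|^4\min(1,|u|^2/r^2),$$
which dominates the fifth-order error. For larger $u$, inequality (1.2) gives $\operatorname{Re}(Q-Q_3)\ge c|u|^2$, while $|f_r|^2\le Cg^{-2/3}$. This proves the claim.

Write $\nu-1=\Delta^3\varpi$. For the gas, $\varpi=0$. For the Ising model, $\varpi$ is a rescaled periodic Green function, and $\int_b|\varpi|\le C\ell^{-6}\le Cg^2$. Then $e^VZ_0=\prod_be^{-E_b}$, where
$$E_b=\int_b\mathcal R(\phi)\,d\nu+\frac d2\int_bf_r(\phi)^2\,(d\nu-dx)+\int_b\varpi\,\Delta^3Q_3(\phi)\,dx.$$

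Let $\phi=\psi+\eta$ as in the definition of the norm, and put $T=\|\psi\|_b+\rho$. The second term is the error in a Riemann sum of mesh $O(g^{1/3})$. It is at most $Cg^{7/3}\min(T,r)^3T\le Cg^{0.29}w(T)$. The third term has modulus at most $Cg^{0.49}(T/\rho)^3$. Its real part is $O(g^{0.49}(T/\rho)^2)$, because the cubic coefficient is imaginary.

Thus $-\operatorname{Re}E_b\le Cg^{0.27}w(T)$ always, and $|E_b|\le Cg^{0.27}(T/\rho)^6$ when $T\le c/g$. For larger $T$, the weight $\Omega(b,\psi)$ exceeds every power of $1/g$. In both cases $|e^{-E_b}-1|\le Cg^{0.27}\Omega(b,\psi)$. We can therefore take $K_0(X)=\prod_{b\subset X}(e^{-E_b}-1)$. ∎

### 2.4. A cluster expansion

The following estimate gives preliminary bounds at every scale. It also evaluates the integral that remains at the last scale.

**Lemma 2.3.** *Consider an effective model. If $m^2\le g^{1/100}$, let $\mathcal C=t\Gamma$ with $0\le t\le1$. If $g^{1/100}<m^2\le1$, let $\mathcal C=\Sigma$. For complex $\phi$ with $\|\phi\|_\Lambda<g^{-1/3}$,*
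$$\mathbb E_{\mathcal C}Z(\phi+\zeta)=\exp\Big(-\frac{ig}6\int\phi^3+\sum_YE(Y,\phi)\Big).$$
*Here $Y$ ranges over unions of blocks, $E(Y,\cdot)$ is analytic and depends only on the field in $Y^+$, and*
$$\sum_{Y\supset b}(1+\operatorname{diam}Y)^2\sup_\phi|E(Y,\phi)|\le g^{1/5}.$$

*Proof.* Let $\zeta$ be real, let $\|\eta\|_\Lambda\le1$, and put $N_b=1+\|\zeta\|_{H^{10}(b^+)}$. Consider the contribution of $b$ to $V(\phi+\zeta+\eta)-\frac{ig}6\int\phi^3$. It has modulus at most $C(g^{1/3}N_b+gN_b^3)$ and real part at least $-C-Cg^{2/3}N_b^2$. The corresponding Boltzmann factor is thus $1+O(g^{1/4}\exp(2g^{1/10}N_b^2))$.

Expand the product of these factors, and merge sets that intersect. This writes $e^{\frac{ig}6\int\phi^3}Z(\phi+\zeta+\eta)$ as a polymer sum $\Xi_{K'}$ with
$$|K'(X)|\le k(X)\exp\Big(Cg^{1/10}\sum_{b\subset X}N_b^2\Big),\qquad\sum_{X\supset b}A^{|X|/2}k(X)\lesssim g^{1/4}.$$

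Expressing moments in terms of cumulants turns $\mathbb E_{\mathcal C}\Xi_{K'}$ into a sum over families of disjoint sets $Y$. The activity of $Y$ is the joint cumulant of $K'(X_1),\dots,K'(X_n)$, where the $X_i$ are the components of $Y$. By the tree formula [1, 8], this cumulant is a sum over trees $\mathcal T$ of averages of Gaussian expectations of
$$\prod_{ij\in\mathcal T}\langle\partial_i,\mathcal C\,\partial_j\rangle\prod_iK'(X_i),$$
where $\partial_i$ differentiates the field in $X_i^+$.

The covariances in this formula are convex combinations of those obtained from $\mathcal C$ by decoupling groups of the $X_i^+$. In $H^{10}$, their operator norm and their trace per block are $O(g^{-1/100})$. The exponential weights therefore have expectation at most $2^{|Y|}$.

Localize both ends of each tree line to blocks by a smooth partition of unity. The derivatives of $\mathcal C(p)$ up to order nine are $O(g^{-1/10}(1+|p|)^{-s})$. By a Fourier expansion, a line from $b$ to $b'$ is a sum of tensor products of unit vectors in $C^6$, with total coefficient $O(g^{-1/10}(1+\operatorname{dist}(b,b'))^{-9})$. By Cauchy's estimate in $\eta$, taking $j$ derivatives of $K'(X)$ and summing over their locations costs at most $C^{|X|+j}j!$. By Cayley's formula, $\sum_{\mathcal T}\prod_i(\deg i)!\le C^nn!$.

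Hence the sets $Y\supset b$ with $n$ components, weighted by $e^{|Y|}(1+\operatorname{diam}Y)^2$, have total activity at most $O(g^{1/4})^n\,O(g^{-1/10})^{n-1}$. The sum over $n$ is $O(g^{1/4})$. The Kotecký–Preiss theorem [23] now gives the expansion of the logarithm, with the same bound up to a constant. ∎

## 3. The renormalization step

In this section we integrate out the field with covariance $\Gamma$, and show that the result is again an effective model.

### 3.1. Statement of the step

Give the monomial $\partial^{\alpha_1}\phi\cdots\partial^{\alpha_n}\phi$ the dimension $2n+\sum|\alpha_i|$. Let $x_b$ be the center of $b$. There is a unique linear combination $K^{\rm loc}(b,\phi)$ of integrals over $b$ of monomials of dimension at most six with the following property. For every polynomial $q$,
$$(K-K^{\rm loc})\big(b,\,t^2q(t(\cdot-x_b))\big)=O(t^7)\quad\text{as }t\to0.$$
Indeed, the equations for its coefficients are triangular. By Cauchy's estimate, the coefficients of degree $n$ are at most $Cg^{1/4}\rho^{-n}$.

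Sum over blocks and integrate by parts. The symmetries of $K$ give
$$\sum_bK^{\rm loc}(b,\phi)=\text{const}-\int\Big(i\dot h\phi+\frac{\dot\mu}2\phi^2+\frac{\dot z}2(\nabla\phi)^2+\frac{i\dot g}6\phi^3\Big),\tag{3.1}$$
where the four dotted coefficients are real and
$$|\dot h|\le Cg^{0.76},\qquad|\dot\mu|+|\dot z|\le Cg^{1.27},\qquad|\dot g|\le Cg^{1.78}.\tag{3.2}$$

**Theorem 3.1 (One step).** *Consider an effective model with $m^2\le g^{1/100}$. Let $u$ be real with $|u|\le2g^{-1/6}$. Put $\mu=\dot\mu+gu$, and assume that $\mu_0+\mu\ge0$. Take $\theta$ and $\Sigma_+$ from Lemma 2.1 with $z=\dot z$, and set*
$$g_+=\theta^3(g+\dot g),\qquad h_+=\theta L^4\big(h+\dot h-\tfrac12gu^2-\mu_0u\big),$$
$$D_+(p)=\theta^{-2}L^{-2}(D+\Gamma)(p/L).$$
*There is an activity $K_+$ such that the new data satisfy all the conditions on an effective model, except possibly the bound on $h_+$. Moreover, with $\phi(x)=\theta L^{-2}\phi'(x/L)$,*
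$$\mathbb E_\Gamma Z(\phi-iu+\zeta)=\text{const}\cdot\exp\Big(-\int\Big(i\mu_0u\phi+\frac\mu2\phi^2+\frac{\dot z}2(\nabla\phi)^2\Big)\Big)Z_+(\phi'),\tag{3.3}$$
*where the constant is nonzero.*

The conditions on $\Sigma_+$ and $D_+$ follow from Lemma 2.1. The next three subsections construct and estimate $K_+$. The construction is local, so the parameters and the activity of any fixed polymer do not depend on the torus once it is large. We write $\rho_+,r_+,\Omega_+$ for the quantities defined by $g_+$, and note that $g_+/g$ is close to $1$.

### 3.2. Shifting the contour

Let $r'=\theta L^{-2}r_+$, and define
$$F=f_{r'}(\phi),\qquad\xi=\zeta-iu-i\Gamma F.$$
Because $F$ is bounded, $\|\xi-\zeta\|_\Lambda\lesssim g^{-1/3}$ for all $\phi'$ in the new domain. This is much smaller than $\rho$. In its strip of analyticity, $Z$ grows at most like a small Gaussian in $\zeta$. The Cameron–Martin formula therefore extends analytically to the shift $-i\Gamma F$:
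$$\mathbb E_\Gamma Z(\phi-iu+\zeta)=\mathbb E_\Gamma\big[e^{i\langle F,\zeta\rangle+\frac12\langle F,\Gamma F\rangle}Z(\phi+\xi)\big].\tag{3.4}$$

Abbreviate $f=f_r(\phi)$, $\tilde f=f_r(\phi+\xi)$ and $f_\infty=g\phi^2/2$. Set
$$I_1=(f_\infty-F)\,\Gamma F+\tfrac12(f-F)\,D(f+F),$$
$$\begin{aligned}I_2={}&i(f_\infty-F)\zeta+\tfrac{ig}2\phi(\xi^2+u^2)+\tfrac{ig}6(\xi^3-iu^3)+ih(\xi+iu)\\&+\tfrac12(\tilde f-f)\,D(\tilde f+f)+\tfrac12\big(1-(1+\dot g/g)^2\big)F\,(D+\Gamma)F.\end{aligned}$$
Expanding the cube gives
$$\begin{aligned}V(\phi+\xi)-i\langle F,\zeta\rangle-\tfrac12\langle F,\Gamma F\rangle={}&\int\Big(\tfrac{ig}6(\phi-iu)^3+ih(\phi-iu)+I_1+I_2\Big)\\&+\tfrac12(1+\dot g/g)^2\langle F,(D+\Gamma)F\rangle.\end{aligned}$$
By scaling, the last term is exactly the term of $V_+(\phi')$ that contains $D_+$.

For a block $B$ in the new units, define
$$R_B=\exp\Big(-\int_{LB}(I_1+I_2)-\sum_{b\subset LB}K^{\rm loc}(b,\phi)\Big).$$
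By (3.1) and (3.4), identity (3.3) holds provided that
$$\Xi_{K_+}(\phi')=\mathbb E_\Gamma\Big[\Xi_K(\phi+\xi)\prod_BR_B\Big].\tag{3.5}$$

### 3.3. Estimates on one block

The decay at large fields comes from $I_1$, through the following lemma.

**Lemma 3.2.** *Let $H_1,H_2$ be even and analytic in a horizontal strip, and nonnegative and increasing on $[0,\infty)$. Assume that each satisfies*
$$H(2t)\le16H(t),\qquad |H(x)|+|xH'(x)|\le CH(|x|).$$
*Let $\mathcal D$ have range $1/10$, and suppose that $|\mathcal D-\hat\pi|\le C\delta\hat\pi(0)$ for a positive measure $\pi$ supported in $|x|\le1/100$. Let $\varphi$ take values in the strip. Suppose that $|\varphi-\lambda|\le C\delta t$ on $B^+$, where $\lambda$ is real and affine with $ct\le\max_B|\lambda|\le Ct$. Then*
$$\operatorname{Re}\int_BH_1(\varphi)\,\mathcal DH_2(\varphi)\ge c\,\hat\pi(0)H_1(t)H_2(t).$$

*Proof.* Near a vertex at which $|\lambda|$ is largest, $B$ contains a cube of side $1/4$ on which $|\lambda|\ge ct$. All integrands are nonnegative when $\varphi=\lambda$ and $\mathcal D=\hat\pi$, so the bound holds in that case.

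The set $\{|\lambda|\le\sqrt\delta\,t\}\cap B^+$ has volume at most $C\sqrt\delta$. Outside it, $|H_i(\varphi)-H_i(\lambda)|\le C\sqrt\delta\,H_i(t)$. Hence this difference has $L^2(B^+)$ norm at most $C\delta^{1/4}H_i(t)$. By Plancherel's theorem, replacing $(\lambda,\hat\pi)$ by $(\varphi,\mathcal D)$ changes the integral by at most $C\delta^{1/4}\hat\pi(0)H_1(t)H_2(t)$. The lemma follows because $\delta$ is small. ∎

Now write $\phi'=\psi+\eta$, with $\psi$ real and $\|\eta\|_B<\rho_+$. Put
$$t=\|\psi\|_B,\qquad T=t+\rho,\qquad\psi_L=\theta L^{-2}\psi(\cdot/L),\qquad N_B=1+\|\zeta\|_{H^{10}(LB^+)}.$$
Let $B^\sharp$ be the union of the old blocks contained in the $L/10$-neighborhood of $LB$. Since $\Gamma$ has bounded operator norm and bounded trace per block in $H^{10}$, there is $c_L>0$ such that
$$\mathbb E_\Gamma\prod_{B\subset U}e^{4c_LN_B^2}\le2^{|U|}$$
for every union $U$ of new blocks. Define $\mathcal W_B=\Omega_+(B,\psi)^{1/4}e^{c_LN_B^2}$. Every fixed polynomial in $N_B$ and $T/\rho$ is $O(\mathcal W_B)$.

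**Lemma 3.3.** *We have*
$$|R_B|\,\Omega(B^\sharp,\psi_L+\zeta)\le C\mathcal W_B,\tag{3.6}$$
$$|R_B-1|\lesssim g^{1/4}\mathcal W_B^2,\qquad\Big|R_B-1+\sum_{b\subset LB}K^{\rm loc}(b,\phi)\Big|\lesssim g^{0.27}\mathcal W_B^2.\tag{3.7}$$

*Proof.* Write $N=N_B$, $T_0=\min(T,r)$ and $\sigma=g^{-1/6}+gT_0^2$. On the region that enters $R_B$,
$$|F|+|f|\lesssim gT_0^2,\qquad|f_\infty-F|+|f-F|\lesssim gT^2T_0^2r^{-2},\qquad|\xi-\zeta|\lesssim\sigma.$$
We also have $|\xi+iu|\lesssim N+gT_0^2$ and $|f_r'(x)|\lesssim g\min(|x|,r)$. Substituting these bounds, and factoring $\xi^2+u^2$, gives
$$|I_1|\lesssim g^{0.27}(T/\rho)^6,\qquad|I_2|\lesssim g^{0.27}N^4(T/\rho)^6.\tag{3.8}$$
The largest coefficients here are $g^2\rho^6r^{-2}$, $g\rho^4r^{-2}$ and $g^2\rho^3g^{-1/6}$. Their exponents in $g$ exceed $0.27$, $0.29$ and $0.30$, respectively.

Next we bound the real part of $I_2$. Let $Q=N+w(T)^{1/2}$. Then $w(T)^{1/2}=g^{1.02}TT_0\ge T/\rho$ and $N+\sigma\lesssim g^{-1/6}Q$. Since $|\operatorname{Im}\phi|\le\rho$, the first term of $I_2$ has real part
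$$O(g\rho TT_0^2r^{-2}N)=O(g^{0.13}Q^2).$$
The real parts of the next four terms are bounded by multiples of $N+\sigma$ times, respectively,
$$g\rho(N+\sigma)+gT\sigma,\qquad g\sigma(N+\sigma),\qquad g^{2/3},\qquad g^2\min(T+N,r)^3.$$
Each of these is $O(g^{0.3}Q)$. For the last one, use $\min(T+N,r)^3\lesssim rT_0^2+r^2N$. The sixth term of $I_2$ is $O(g^{2.78}T_0^4)=O(g^{0.74}Q^2)$.

The sum $\sum_bK^{\rm loc}(b,\phi)$ has modulus $O(g^{1/4}(T/\rho)^3)$. Its real part is $O(g^{1/4}(T/\rho)^2)$, because $\dot g$ is real. Altogether,
$$\log|R_B|\le-\operatorname{Re}\int_{LB}I_1+O(g^{0.13}Q^2).\tag{3.9}$$
By scaling and the inequality $w(a+b)\le16(w(a)+w(b))$,
$$\log\Omega(B^\sharp,\psi_L+\zeta)\le CL^6w(L^{-2}t)+CL^{-2}g^{1/10}|\psi|_B^2+O(g^{1/10}N^2).$$
Thus (3.6) follows once we show that
$$CL^6w(L^{-2}t)-\operatorname{Re}\int_{LB}I_1\le1+\tfrac18\big(w(t)+g^{1/10}|\psi|_B^2\big).\tag{3.10}$$
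Note that $L^6w(L^{-2}t)$ equals $L^{-2}w(t)$ if $t\le r$, and is at most $L^2w(t)$ for all $t$. There are three cases.

If $t\le\rho/\delta$, then (3.10) follows from (3.8).

If $t>\rho/\delta$ and $|\psi|_B\ge\delta t$, then both terms on the left of (3.10) are $O(g^2r^2t^2)=O(g^{2/3}|\psi|_B^2)$. This suffices.

In the remaining case, the Poincaré and Sobolev inequalities give a real affine $\lambda$ with $\|\phi'-\lambda\|_B\le C\delta t$. For $r'<R\le\infty$,
$$f_R(x)-f_{r'}(x)=\frac{gx^4}2\,\frac{r'^{-2}-R^{-2}}{(1+x^2/R^2)(1+x^2/r'^2)}.$$
This function, $f_{r'}$ and $f_r+f_{r'}$ satisfy the hypotheses of Lemma 3.2 in $|\operatorname{Im}x|\le r'/2$, with absolute constants. Apply that lemma to both terms of $I_1$ in the new units, with $\mathcal D=\Gamma(\cdot/L)$ and $\mathcal D=D(\cdot/L)$. Both integrals have nonnegative real part, which proves (3.10) for $t\le r$. For $t>r$, the first has real part at least
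$$cg^2r^2t^2=cg^{-0.04}w(t),$$
and this exceeds $CL^2w(t)$. So (3.10) holds in all cases.

Finally, (3.7) follows from (3.6), (3.8), the bound on $K^{\rm loc}$, and Taylor's formula for the exponential. ∎

The next lemma is the source of the contraction.

**Lemma 3.4.** *We have $\sum_{b\subset LB}|(K-K^{\rm loc})(b,\phi)|\le CL^{-1}g^{1/4}\,\Omega_+(B,\psi)$.*

*Proof.* Suppose first that $T\le L\rho$. Then $|\nabla^k\phi|\le CL^{-2-k}T$ for $k\le6$, and in particular $\|\phi\|_b\le\rho/2$. The terms of degree at least four in the Taylor series of $K(b,\cdot)$ sum to at most $Cg^{1/4}L^{-8}(T/\rho)^4$.

For $1\le n\le3$, the part of $K-K^{\rm loc}$ of degree $n$ is an $n$-linear form of norm at most $Cg^{1/4}\rho^{-n}$. It vanishes on tuples of monomials in $x-x_b$ of total degree at most $6-2n$. Expanding $\phi$ about $x_b$ bounds it by
$$Cg^{1/4}(L^{-2}T/\rho)^nL^{-(7-2n)}=Cg^{1/4}L^{-7}(T/\rho)^n.$$
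There are $L^6$ blocks, and $(T/\rho)^4\le C\Omega_+$. This proves the bound.

If $T>L\rho$, the sum is at most $CL^6g^{1/4}\Omega_+^{1/2}$. This is enough, because $\Omega_+\ge e^{cL^4}$ in this case. ∎

### 3.4. Reblocking

*Proof of Theorem 3.1.* We assign to each old polymer $X$ a *support*, which is a new polymer. If $|X|>L/10$, the support consists of the new blocks that contain a block of $X$. There are at most $C|X|/L\le|X|/2$ of these. If $|X|\le L/10$, split $K(X)$ into $|X|$ equal parts indexed by $b\subset X$. The support of such a part is the single new block containing $b$. In either case, $X$ is covered by the sets $B^\sharp$ with $B$ in the support.

In each term of (3.5), keep the factors $R_B$ on the union of the supports. On all other blocks write $R_B=1+(R_B-1)$ and expand. We use the word *item* for a polymer factor, or for a factor $R_B-1$, whose support is $B$. Define $K_+(U)$ as the expectation of the sum of all terms whose supports have union $U$.

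Disjoint new polymers are at distance at least $L$ in the old units. The old polymers assigned to them are therefore automatically disjoint. The terms attached to $U$ depend only on $\phi'$ in $U^+$ and on $\zeta$ in $LU^+$. Since $\Gamma$ has range $L/20$, the expectation factorizes over components, which proves (3.5). The construction preserves analyticity and the symmetries.

It remains to bound the norm. The argument of $K$ is $\psi_L+\zeta$ plus a complex field of norm at most $\rho/2$. Old polymers in one term are disjoint, so their weights multiply to at most $\prod_B\Omega(B^\sharp,\psi_L+\zeta)$, where $B$ runs over their supports. By Lemma 3.3, each term of $K_+(U)$ has norm at most $C^{|U|}$ times a product of item weights. The weight of a polymer item is its norm, and the weight of a block item is $O(g^{1/4})$.

We split the terms into three groups.

*At least two items.* The items whose support contains a given block, each multiplied by $(CA)^{|\text{support}|}$, have total weight $O(g^{1/4})$. The supports in a term form a connected family. Summing over spanning trees shows that these terms contribute $O(g^{1/2})$ to $\|K_+\|$.

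*One polymer with $|X|\ge2$.* Its support has at most $|X|/2$ blocks. These terms contribute at most $CL^6A^{-1}\|K\|$.

*The remaining terms.* Their support is a single block $B$, and their sum is the expectation of
$$R_B-1+R_B\sum_{b\subset LB}K(b,\phi+\xi).$$
By Cauchy's estimate, $|K(b,\phi+\xi)-K(b,\phi)|\lesssim g^{1/4}\rho^{-1}\|\xi\|_b\mathcal W_B$. With (3.7), the last display is therefore
$$\sum_{b\subset LB}(K-K^{\rm loc})(b,\phi)+O(g^{0.27}\mathcal W_B^4).$$

Lemma 3.4 now gives
$$\|K_+\|\le\big(CL^{-1}+CL^6A^{-1}+O(g^{0.02})\big)g^{1/4}\le g_+^{1/4}.\qquad∎$$

## 4. The flow of the coupling constant

The bounds (3.2) are too weak to reveal the logarithm. In this section we extract the exact one-loop flow from the identity (3.3).

When $m=0$, we call the step with $u=-\dot\mu/g$ *massless*. It has $\mu=\mu_0=m_+=0$ and $|u|\le Cg^{0.27}$. Starting from Lemma 2.2, perform massless steps for as long as $|h_j|\le g_j^{2/3}$. Put
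$$\Theta_j=\theta_0\cdots\theta_{j-1},\qquad\Upsilon_j=g_j^{-1/3}\Theta_j^{-3},\qquad\kappa=\frac{\log L}{64\pi^3}.$$

**Theorem 4.1 (Asymptotic freedom).** *Along this flow, $g_j\le2g_0$. Moreover, $jg_j^2\to2/(3\kappa)$ as $j\to\infty$, and $\Upsilon_j/\Upsilon_i\to1$ as $j\ge i\to\infty$. Both limits are uniform over the values of $\tau$ for which the flow reaches step $j$.*

Fix a step $j$, and write $g=g_j$. By (3.2), $g_{i+1}/g_i=1+O(g_i^{0.78})$. So $g_i=g(1+O(g^{0.7}))$ throughout any window of $O(\log\frac1g)$ steps ending at $j$. Until the end of Section 4.2, we assume that $j$ exceeds a large multiple of $\log\frac1g$, and we work in such a window.

### 4.1. Irreducible vertices

Let $S=-\log Z$, up to an additive constant. By (3.3), a massless step consists of four operations. The first three are continuous in a parameter $t\in[0,1]$.

1. Convolve $e^{-S}$ with the Gaussian measure of covariance $t\Gamma$.
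2. Translate the argument by $-itu$.
3. Subtract $\frac{t\dot z}2\int(\nabla\phi)^2$.
4. Rescale.

Let $S^{(n)}(p_1,\dots,p_n)$ be the $n$th derivative of $S$ at $0$ along plane waves of total momentum zero, per unit volume. Lemma 2.3 and locality allow us to pass to infinite volume. For such a function of momenta, $O(\epsilon)$ will mean that it and its first two derivatives are $\lesssim\epsilon(1+|p|)^k$ for some $k$. Only finitely many exponents $k$ occur below, and they do not depend on $s$. We take $s$ larger than all of them by at least $20$, so that integrals against $\Gamma$ converge.

Lemma 2.3 and Cauchy's estimate give, throughout all four operations,
$$S^{(n)}=ig\,1_{\{n=3\}}+O(g^{1/5+n/3}).\tag{4.1}$$
During the first operation, $S$ satisfies Polchinski's equation [29],
$$\partial_tS=\tfrac12\operatorname{Tr}\Gamma S''-\tfrac12\langle S',\Gamma S'\rangle.$$

For the Ising model, $Z_i$ is invariant only under translations by $\ell^{-1}L^{-i}\mathbb Z^6$. The last term then also contains contributions in which the momentum of $\Gamma$ is shifted by a nonzero vector of the dual lattice. Their vertices obey the error bound in (4.1). By the decay of $\Gamma$, these contributions sum to $O(L^{-7i})=O(g^4)$.

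We shall compute modulo $O(g^4)$, so these terms can be dropped. Also, $S^{(n)}=O(g^{n/3})$, so any product of vertices of total degree at least twelve can be dropped. Every formal series below is thereby a finite sum. None of the operations lowers total degree, if $\dot zp^2$ is counted as a vertex of degree two.

We pass to one-particle irreducible vertices, as in [26]. Define
$$G(\psi)=S(\phi)-\tfrac12\langle S'(\phi),DS'(\phi)\rangle,\qquad\phi=\psi+DS'(\phi),$$
where the second equation is solved by iteration. During the first operation, $D$ is replaced by $D_t=D+t\Gamma$, and during the next two by $D+\Gamma$. The vertex $G^{(n)}$ is a sum over trees with vertices $S^{(k)}$ and lines $D$. By (4.1),
$$G^{(2)}=O(g^{13/15}),\qquad G^{(3)}=ig+O(g^{6/5}),\qquad G^{(n)}=O(g^{n/3}).\tag{4.2}$$

Differentiating the definition gives $G'(\psi)=S'(\phi)$ and $S''=G''(1+DG'')^{-1}$. It also shows that a variation of $S$ and $D$ changes $G$ by $\partial_tS+\frac12\langle S',(\partial_tD)S'\rangle$. The four operations therefore act by
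$$\partial_tG=\tfrac12\operatorname{Tr}\Gamma\big(G''-G''D_tG''+G''D_tG''D_tG''-\cdots\big),\tag{4.3}$$
$$\partial_tG^{(n)}(p)=-iu\,G^{(n+1)}(p,0),\tag{4.4}$$
$$\partial_tG=-\frac{\dot z}2\int\big(\nabla(\psi+(D+\Gamma)G'(\psi))\big)^2,\tag{4.5}$$
$$G_+^{(n)}(p)=\theta^nL^{6-2n}G^{(n)}(p/L).\tag{4.6}$$

**Lemma 4.2.** *Throughout step $j$, we have $G^{(n)}=O(g^{13/4})$ for $n\ge4$, and $G^{(3)}-G^{(3)}(0)=O(g^{9/4})$.*

*Proof.* Suppose that $G^{(n)}=O(g^\alpha)$ for all $n\ge4$ throughout a window. By (4.2), this holds with $\alpha=4/3$. We improve $\alpha$ to $\alpha'=\min(\alpha+\frac23,\frac{13}4)$ by downward induction on $n$. For $n\ge12$ there is nothing to prove.

Take $4\le n\le11$. The contribution of (4.4), and that of the first term of (4.3), involve only higher vertices. They are $O(g^{\alpha'})$ by induction. Any other term of (4.3) either contains a vertex of degree at least four and one further vertex, or contains at least four cubic vertices. It is thus $O(g^{\alpha+2/3}+g^4)$. The contribution of (4.5) is $O(|\dot z|(g^\alpha+g^2))$.

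So the first three operations change $G^{(n)}$ by $O(g^{\alpha'})$. The rescaling (4.6) contracts its weighted norm by at least a factor of two. After discarding the first $O(\log\frac1g)$ steps of the window, we get $G^{(n)}=O(g^{\alpha'})$. Three rounds of this argument give $\alpha=13/4$.

It follows that the first three operations change $G^{(3)}$ by $O(g^3+|\dot z|g)=O(g^{9/4})$. Rescaling contracts its first and second derivatives by $\theta^3/L$. One more application of the same argument proves the second claim. ∎

### 4.2. The one-loop coefficients

At the start of step $j$, write $G^{(3)}(0)=i\lambda_j$ and $x_j=\frac1{12}\Delta_pG^{(2)}(p,-p)|_{p=0}$. These numbers are real by the symmetries of $Z$. With $\int_q=(2\pi)^{-6}\int dq$, define
$$\kappa_j=\int_q\big((D+\Gamma)^3-D^3\big),\qquad\kappa_j'=\frac1{24}\int_q\big(|\nabla(D+\Gamma)|^2-|\nabla D|^2\big).$$

**Lemma 4.3.** *We have*
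$$\lambda_{j+1}=\theta_j^3\lambda_j\big(1-\kappa_jg^2+O(g^{2.1})\big),$$
$$1+x_{j+1}=\theta_j^2(1+x_j)\big(1-\kappa_j'g^2+O(g^{2.1})\big).$$

*Proof.* By (4.2) and Lemma 4.2, equation (4.3) gives
$$\partial_tG^{(3)}(0)=3(ig)^3\int_q\Gamma D_t^2+O(g^{3.2}),$$
$$\partial_tG^{(2)}(p,-p)=g^2\int_q\Gamma(q)D_t(q+p)+O(g^{2.2}).$$
Integrating in $t$, and by parts in $q$, produces $\kappa_j$ and $\kappa_j'$.

By Lemma 4.2, operation (4.4) changes $\lambda$ by $O(g^{13/4})$ and $x$ by $O(g^{9/4})$. Operation (4.5) leaves $\lambda$ unchanged and adds $-\dot z(1+O(g^{13/15}))=-\dot z+O(g^{2.1})$ to $x$. Now apply (4.6), and use $\theta^2(1+\dot z)=1$. ∎

**Lemma 4.4.** *There are uniformly bounded sequences $J_j,J_j'$ such that*
$$\kappa_j=\kappa+J_{j+1}-J_j+O(g),\qquad\kappa_j'=\frac\kappa6+J'_{j+1}-J'_j+O(g).$$

*Proof.* The bounds in this proof are pointwise. Since all covariances are nonnegative, the definitions of $D_+$ and $\Sigma_+$ give
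$$(D_{i+1}+\Sigma_{i+1})(p)=(1+O(\dot z_i))\,L^{-2}(D_i+\Sigma_i)(p/L).$$
At every step, $p^2(D_i+\Sigma_i)=1+O(p^2)$. Iterating over $\log\frac1g$ steps shows that
$$D_j=\bar D_j+O\big(g(1+p^{-2})\big),\qquad\bar D_j:=p^{-2}-\Sigma_j.$$
We may therefore replace $D_j$ by $\bar D_j$ in $\kappa_j$ and $\kappa_j'$, at a cost $O(g)$. For $\kappa'_j$, first move both derivatives onto $\Gamma$.

Put $k(p)=p^2L^{-2}\Sigma_j'(p/L)$. Then
$$L^{-2}(\bar D_j+\Gamma_j)(p/L)-\bar D_{j+1}(p)=\frac{\dot z\,k(1-k)}{p^2(1+\dot zk)}.$$
The right side and its gradient are $O(g(1+|p|)^{-s})$. Each $\bar D_j$ is smooth, and equals $p^{-2}+O(|p|^{-s})$ at infinity. Hence
$$J_j=\int_q\big(\bar D_j^3-|q|^{-6}1_{|q|>1}\big),\qquad J_j'=\frac1{24}\int_q\big(|\nabla\bar D_j|^2-4|q|^{-6}1_{|q|>1}\big)$$
are bounded. Apart from the cutoff at $|q|=1$, both integrals are invariant under $\bar D\mapsto L^{-2}\bar D(\cdot/L)$. The lemma follows because $\int_q|q|^{-6}1_{1/L<|q|<1}=\kappa$. ∎

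### 4.3. Solving the recursion

*Proof of Theorem 4.1.* We argue by induction on $j$, assuming $g_i\le2g_0$ at earlier steps. Let $j_0=\lceil(\log g_0)^2\rceil$. By (3.2), $g_j/g_0$ is close to $1$ for $j\le j_0$, and $g_j^{-0.78}\le g_0^{-0.78}+O(j)$ for all $j$. The preceding lemmas therefore apply whenever $j\ge j_0$. Define
$$X_j=\lambda_j\Theta_j^{-3}(1+J_jg_j^2),\qquad Y_j=(1+x_j)\Theta_j^{-2}(1+J_j'g_j^2),\qquad e_j=X_j^2/Y_j^3.$$
Then $e_j=g_j^2(1+O(g_j^{1/5}))$, and
$$\frac{X_{j+1}}{X_j}=1-\kappa e_j+O(e_j^{1.05}),\qquad\frac{Y_{j+1}}{Y_j}=1-\frac\kappa6e_j+O(e_j^{1.05}).$$
Consequently
$$\frac{e_{j+1}}{e_j}=1-\frac{3\kappa}2e_j+O(e_j^{1.05}).$$
So $e_j$ decreases, which closes the induction, and $je_j\to2/(3\kappa)$. The increments of $\log(X_je_j^{-2/3})$ are $O(e_j^{1.05})$, and these are summable. Finally, $X_je_j^{-2/3}=\Upsilon_j(1+O(g_j^{1/5}))$. ∎

## 5. Behavior near the edge

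We now locate the edge through the flow of $h_j$. We then compute the second and third derivatives of the free energy, and integrate the relation between them.

### 5.1. A zero-free region

Let $\tau_0=\tau_*-g_0^{2/3}/\alpha_0$ be the left endpoint of the interval allowed in Lemma 2.2. For the gas, $\tau_0<\tau_*=-1$, so the corresponding activity lies in Groeneveld's disc. The following lemma is the counterpart for the Ising model.

**Lemma 5.1.** *For the Ising model with $\ell$ large, $\mathcal Z$ has no zeros in $[-\tau_0,\tau_0]$.*

*Proof.* Let $J_{xy}=\beta\ell^{-6}v((x-y)/\ell)$. By Poisson summation, $\bar J=\sum_yJ_{xy}=\beta+O(\varepsilon^2)$. Let $\mathcal F$ be minus the logarithm of the partition function with couplings $tJ$ and fields $i\tau_x$. Then
$$\partial_t\mathcal F=\tfrac12\sum_{x,y}J_{xy}\big(\partial_x\mathcal F\,\partial_y\mathcal F-\partial_x\partial_y\mathcal F\big).$$

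Shlosman's inequality [32] (see also [11]) says that every zero-field joint cumulant of $2k$ spins, not necessarily distinct, has sign $(-1)^{k-1}$. Thus the nonconstant Taylor coefficients of $\mathcal F$ are nonnegative. At a uniform field $\tau$, the odd series $\mathsf m=\partial_x\mathcal F$ therefore satisfies $\partial_t\mathsf m\le\bar J\mathsf m\,\partial_\tau\mathsf m$ coefficientwise. It equals $\tan\tau$ at $t=0$.

By induction on the degree, its coefficients are bounded by those of the solution of $\mathsf m=\tan(\tau+t\bar J\mathsf m)$. At $t=1$, that series converges for
$$|\tau|<\max_{0<x<\pi/2}(x-\bar J\tan x)=\tau_*+O(\varepsilon^2).$$
Since $\tau_*-\tau_0$ is of order $\varepsilon^{5/3}$, the lemma follows. ∎

### 5.2. Leaving the critical trajectory

In a massless step, $h_+=\theta L^4(h+O(g^{0.76}))$. Say that $\tau$ *exits positively at step $j$* if the flow reaches step $j$ and a further massless step would give $h_{j+1}>g_{j+1}^{2/3}$. Define negative exit in the same way, with $h_{j+1}<-g_{j+1}^{2/3}$.

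For fixed $j$, all parameters are continuous in $\tau$. This follows by induction from dominated convergence in the definition of $K_+$, together with Cauchy's formula. If $|h_i|$ is close to $g_i^{2/3}$, the flow exits at step $i$ with the sign of $h_i$. The sets of positive and negative exits are therefore disjoint and open in the interval $|h_0|\le g_0^{2/3}$. They contain its left and right endpoints, respectively.

Let $\tau_1$ be the smallest point of this interval that does not exit positively. It cannot exit negatively either, so its flow continues forever. Each $\tau\in[\tau_0,\tau_1)$ exits positively at some step $j=j(\tau)$, and $j\to\infty$ as $\tau\uparrow\tau_1$. Theorem 4.1 and the continuity of each $\Upsilon_i$ give a constant $c_1>0$ such that
$$g_j\Theta_j^{-3}=\Upsilon_jg_j^{4/3}\sim c_1j^{-2/3}\qquad(\tau\uparrow\tau_1).\tag{5.1}$$

From step $j$ onward, we choose $u$ so that $h_+=0$:
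$$gu=\sqrt{\mu_0^2+2g(h+\dot h)}-\mu_0.$$
The new mass is
$$m_+^2=\theta^2L^2\Big(\dot\mu+\sqrt{\mu_0^2+2g(h+\dot h)}\Big).$$

At step $j$, we have $\mu_0=0$ and $\frac23L^{-4}g^{2/3}\le h+\dot h\le2g^{2/3}$. Hence $|u|\le2g^{-1/6}$ and $m_+^2\ge g_+^{5/6}$.

At later steps, $h=0$, $m^2\ge g^{5/6}$ and $\mu_0=m^2(1+O(m^2))$. Since $g\dot h/\mu_0^2=O(g^{0.09})$, we get $|u|\le g^{-1/6}$, and $m_+^2/(L^2m^2)$ is close to $1$. So Theorem 3.1 applies at each of these steps.

Stop at the first $n$ with $m_n^2>g_n^{1/100}$. Then $m_n^2\lesssim g_n^{1/100}$ and $n-j=O(\log\frac1{g_j})$. The masses grow geometrically, so
$$g_n/g_j,\qquad\Theta_n/\Theta_j,\qquad\prod_{i<n}k_i$$
are all $1+O(g_j^{1/100})$. Here $k_i$ denotes the value of $1+\mu_0\Gamma(0)$ at step $i$.

### 5.3. The free energy

We first justify constant imaginary shifts of the field. At every step, $c\mapsto Z(\phi+c)$ is entire for almost every $\phi$, and $\int|Z(\phi+ic)|\,d\mathbb P_\Sigma$ is locally bounded in $c\in\mathbb R$. This holds initially by (1.1). It passes from $Z$ to $Z_+$ by (3.3) and Fubini's theorem. Cauchy's theorem therefore applies to the spatial average of the field.

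For real $x$, we have
$$\mathbb E_\Gamma\big[Z(\phi+\zeta)e^{ix\int\zeta}\big]=e^{-\frac12|\Lambda|\Gamma(0)x^2}\,\mathbb E_\Gamma Z(\phi+ix\Gamma(0)+\zeta).$$
Integrate against $e^{ix\int\phi}\,d\mathbb P_{\Sigma'}$, shift $\phi$ by $-i(u+x\Gamma(0))$, and apply (3.3). With $k=1+\mu_0\Gamma(0)$, this gives
$$\int Ze^{ix\int\phi}\,d\mathbb P_\Sigma=\text{const}\cdot e^{|\Lambda|(kux+\frac12k\Gamma(0)x^2)}\int Z_+e^{ik\theta L^4x\int\phi'}\,d\mathbb P_{\Sigma_+},\tag{5.2}$$
where $\Lambda$ is the torus at the current scale and the constant is nonzero and independent of $x$.

Put $\alpha_{i+1}=k_i\theta_iL^4\alpha_i$, and iterate (5.2) starting from Lemma 2.2. At step $n$, complete the square and apply Lemma 2.3 to the constant field $i\alpha_nx/m_n^2$. For $F_\Lambda=-|\Lambda|^{-1}\log\mathcal Z$ on the original torus, we obtain
$$F_\Lambda(\tau+x)=q(x)+L^{-6n}\Big(\frac{\alpha_n^2x^2}{2m_n^2}+\frac{g_n}6\Big(\frac{\alpha_nx}{m_n^2}\Big)^3+O(g_n^{1/5})\Big).\tag{5.3}$$
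Here $q$ is a quadratic polynomial with
$$|q''|\lesssim\sum_{i<n}L^{-6i}\alpha_i^2\lesssim L^{-6n}\alpha_n^2.$$
By analytic continuation, (5.3) holds in the complex disc $|\alpha_nx/m_n^2|<g_n^{-1/3}$. In particular, $\mathcal Z$ has no zeros in this disc, and the disc does not depend on the torus.

These discs cover $[\tau_0,\tau_1)$, and they connect to the region of Section 5.1. For the Ising model, $F_\Lambda''$ therefore converges along this interval to $F''=\ell^6\chi$, and $\mathcal N$ has no mass in $[0,\tau_1)$. For the gas, Vitali's theorem shows that $F''_\Lambda$ converges to the analytic continuation $F''$ of $\sum_kk^2|\mathsf b_k|z^k$, where $z=\varepsilon^{-2}e^{\tau-\varepsilon^2v(0)/2}$.

### 5.4. Proofs of the main results

*Proof of Theorems 1.1 and 1.2.* Let $\tau\uparrow\tau_1$. Then $n\sim j\to\infty$, while $g_n\to0$ and $m_n\to0$. Cauchy's estimate in (5.3) gives
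$$F''(\tau)\sim L^{-6n}\alpha_n^2m_n^{-2},\qquad F'''(\tau)\sim L^{-6n}\alpha_n^3g_nm_n^{-6}.$$
We have $\alpha_n\sim\alpha_0L^{4n}\Theta_j$. By Theorem 4.1, $\log\Theta_j$ and $\log m_n$ are $o(n)$. Hence $\log F''\sim2n\log L$, and (5.1) yields
$$\frac{F'''}{(F'')^3}\sim\alpha_0^{-3}g_j\Theta_j^{-3}\sim c_2(\log F'')^{-2/3}$$
for a constant $c_2>0$.

In particular, $F''$ is eventually increasing and tends to infinity. Integrating the last relation gives
$$\tau_1-\tau\sim\frac1{c_2}\int_{F''(\tau)}^\infty\frac{(\log y)^{2/3}}{y^3}\,dy\sim\frac{(\log F''(\tau))^{2/3}}{2c_2F''(\tau)^2}.$$
Therefore, for a constant $c_3>0$,
$$F''(\tau_1-x)\sim c_3\,x^{-1/2}\Big(\log\frac1x\Big)^{1/3}.\tag{5.4}$$

For the Ising model, the divergence in (5.4) puts $\tau_1$ in the support of $\mathcal N$. So $\tau_1=\tau_c$, and the first claim of Theorem 1.1 follows. Also,
$$\chi(\tau_c-x)=\int\frac{d\mathcal N(t)}{(t-\tau_c+x)^2}+O(1).$$
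Karamata's Tauberian theorem for Stieltjes transforms [5, Section 1.7] says the following, for $\mathcal L$ slowly varying at zero. This integral is asymptotic to $\frac{3\pi}4x^{-1/2}\mathcal L(x)$ if and only if $\mathcal N([\tau_c,\tau_c+x])\sim x^{3/2}\mathcal L(x)$. This proves the second claim.

For the gas, the series $\sum_kk^2|\mathsf b_k|z^k$ has nonnegative coefficients. By Pringsheim's theorem, its radius of convergence is its first singularity on the positive axis, which is the value of $z$ at $\tau_1$. So (5.4) is the first claim of Theorem 1.2. The second follows from Karamata's Tauberian theorem for power series [5, Corollary 1.7.3]. ∎
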